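\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\dist}{\mathrm{dist}}

\title[Rigidity of stationary measures]{Random products of birational maps: rigidity of stationary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove measure rigidity for all finitely supported, non-elementary random walks by birational maps of a complex projective surface. Consider an ergodic stationary measure which charges no curve and integrates the logarithm of the distance to the exceptional sets. If it is hyperbolic, its unstable conditional measures are invariant by a real line or a real plane of translations. If the maps preserve a meromorphic two-form, it is invariant. If it is invariant and has positive entropy for one element of the group, it is absolutely continuous, either on the surface or on totally real surfaces.
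\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective surface and let $\mu$ be a probability measure on $\Bir(X)$ with finite support $\Sigma$. The main example is the Cremona group $\Bir(\PP^2)$. An itinerary $\omega=(f_n)_{n\geq1}\in\Omega:=\Sigma^\N$ determines the maps $f^n_\omega:=f_n\cdots f_1$. The statistics of random orbits are governed by the \textbf{stationary} measures, that is, the probability measures satisfying $\nu=\sum\mu(f)f_*\nu$. We call $\mu$ \textbf{non-elementary} if the semigroup generated by $\Sigma$ contains two loxodromic isometries of the Picard--Manin hyperbolic space with no common fixed point at infinity.

For non-elementary walks by automorphisms, stationary measures are known to be rigid \cite{CD,Roda}. With the birational case in view, Nerri\`ere \cite{N2} constructed limit currents for generic walks on the Cremona group, and showed that they depend on the itinerary. Here we prove the rigidity itself, with no genericity assumption.

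For $f\in\Bir(X)$, let $Z_f$ be the algebraic set where $f$ is not a local isomorphism, and put $\delta_f:=\min(1,\dist(\cdot,Z_f))$. A probability measure $\nu$ is \textbf{adapted} to $f$ if $\log\delta_f\in L^1(\nu)$. A stationary measure is adapted if it is adapted to each $f\in\Sigma$. This is the usual condition under which Lyapunov exponents and Pesin theory are available for meromorphic maps \cite{KS,DT}. It allows the support of $\nu$ to contain indeterminacy points. We say that $\nu$ is \textbf{Zariski diffuse} if every algebraic curve has measure zero.

An adapted ergodic stationary measure has two Lyapunov exponents $\lambda^+\geq\lambda^-$, a fiber entropy $h\geq0$ and a Furstenberg entropy $I\geq0$. The last one vanishes exactly when $\nu$ is invariant by every $f\in\Sigma$. The measure is \textbf{hyperbolic} if $\lambda^+>0>\lambda^-$. Its unstable manifolds then carry a canonical affine coordinate. See Section \ref{s2}.

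\begin{thm}\label{A}
Let $\mu$ be a finitely supported, non-elementary probability measure on $\Bir(X)$. Let $\nu$ be an ergodic stationary measure which is adapted, Zariski diffuse and hyperbolic.
\begin{enumerate}
\item For $\nu$-almost every $x$, the law of the stable direction $E^s(\omega,x)$ has no atom.
\item The translations preserving the unstable conditional measures form a real vector space $V\subset E^u$ of dimension $d\in\{1,2\}$. If $d=2$, these measures are Lebesgue measures, so $\nu$ is an SRB measure. If $d=1$, there is a measurable $\Sigma$-equivariant field of totally real planes $P(x)\subset T_xX$ such that $V=P\cap E^u$ and $P\cap E^s$ is a real line.
\item We have $d\lambda^+\leq h\leq d|\lambda^-|-I$. In particular $h>0$ and $\lambda^++\lambda^-\leq0$.
\end{enumerate}
\end{thm}

The first consequence is a stiffness theorem, in which hyperbolicity is not assumed.

\begin{thm}\label{B}
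Let $\mu$ be as above and let $\nu$ be an ergodic, adapted, Zariski diffuse stationary measure. If $\lambda^++\lambda^-\geq0$, then $\nu$ is invariant. This applies whenever there is a non-zero meromorphic two-form $\Theta$ with $f^*\Theta=c_f\Theta$ for all $f\in\Sigma$, where the constants satisfy $\sum\mu(f)\log|c_f|\geq0$.
\end{thm}

We then describe invariant measures. Under hypothesis (a) below, the statement involves no random walk.

\begin{thm}\label{C}
Let $\Gamma\subset\Bir(X)$ be a finitely generated non-elementary group. Let $\nu$ be an ergodic $\Gamma$-invariant probability measure, Zariski diffuse and adapted to the elements of $\Gamma$. Assume one of the following:
\begin{enumerate}
\item[(a)] $h_\nu(f)>0$ for some $f\in\Gamma$;
\item[(b)] $\nu$ is hyperbolic for some non-elementary $\mu$ whose support is a finite generating set of $\Gamma$.
\end{enumerate}
Then either $\nu$ is absolutely continuous with respect to the volume of $X$, or it is carried by countably many totally real $C^1$ surfaces and is absolutely continuous with respect to their area.
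\end{thm}

Both cases occur. The first is realized by $\mathrm{SL}_2(\Z)$ acting on the square of an elliptic curve. For the second, take the Haar measure of the torus $\{|z|=|w|=1\}\subset\PP^2$ and the group generated by the monomial maps and finitely many maps $(z,w)\mapsto(z,B(z)w)$, with $B$ a finite Blaschke product.

\subsection{Related results: Stationary measures in smooth dynamics}
The exponential drift was introduced by Benoist--Quint \cite{BQ} and developed by Eskin--Mirzakhani \cite{EM}. Brown--Rodriguez Hertz \cite{BRH} used it for diffeomorphisms of closed real surfaces. They showed that a hyperbolic stationary measure is finitely supported, is SRB, or has a non-random stable direction. Brown--Eskin--Filip--Rodriguez Hertz \cite{BEFRH} treat diffeomorphisms in higher dimension. A group of birational maps need not act by diffeomorphisms on any open set containing the measure, so we give a direct proof of the drift we need.

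\subsection{Related results: Stationary measures in holomorphic dynamics}
For automorphisms of projective surfaces, Cantat--Dujardin \cite[Theorem C]{CD} proved that the stable direction of a Zariski diffuse hyperbolic measure is random, unless the measure is invariant with zero fiber entropy. For real automorphisms acting on $X(\R)$, they obtained the analogues of Theorem \ref{B} and, when $\nu$ is ergodic for $f$, of Theorem \ref{C}.(a).

Roda \cite{Roda} treated the complex case for automorphisms, using \cite{BEFRH}. She assumes $\lambda^++\lambda^-\geq0$ and that there is no invariant curve. She shows that a hyperbolic stationary measure is then invariant, and that it is finitely supported, absolutely continuous, or has absolutely continuous and jointly integrable conditional measures on real curves. This is the closest earlier result.

Two families of non-compact surfaces have also been studied. Cantat--Dupont--Martin-Baillon \cite{CDMB} classified stationary measures on Markov surfaces, and Nerri\`ere \cite{N1} treated purely loxodromic groups of automorphisms of $\C^2$. In both cases the indeterminacy points lie at infinity, and stationary measures are shown to have compact support.

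\subsection{Ingredients of the proof}
In \cite{CD,N1}, stable manifolds are told apart by means of Green currents or Green functions. For birational maps, the currents of \cite{N2} require a generic $\mu$, and the potentials are unbounded. We use a different argument, which needs no current.

Let $L$ be a hyperplane class, and let $g,g'$ be two independent random products of length $n$. A theorem of Maher--Tiozzo \cite{MT} and Siu's bigness criterion show that $g^*L+g'^*L-e^{cn}L$ is big with high probability. By Jensen's formula, one of $g$ and $g'$ then multiplies the Nevanlinna characteristic of a given entire curve by about $e^{cn}$. A non-random family of stable manifolds would thus be both expanded and contracted by the walk. This use of Siu's criterion is analogous to Xie's recursive inequalities for degrees and heights \cite{Xie}.

It follows that two random stable manifolds through a point have a finite order of contact $k$. We run the drift for an arbitrary $k$, and deduce only afterwards that $k=1$. This is how we dispose of the zero entropy case. The architecture of the drift, with its time change and reverse martingale, comes from \cite{EM,BRH}. Stiffness follows by comparing two entropy estimates, as in \cite{BRH,BEFRH,Roda}.

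Our theorems do not cover non-adapted measures. They do not describe stationary measures with $\lambda^-<0$ and $\lambda^+\leq0$, nor invariant measures satisfying neither hypothesis of Theorem \ref{C}.

\begin{quest}
Can a non-elementary subgroup of $\Bir(X)$ preserve an adapted Zariski diffuse measure whose two exponents vanish?
\end{quest}

\subsection{Organization of the paper}
Section \ref{s2} sets up Pesin theory. Section \ref{s3} contains the argument on entire curves, and is the only place where global geometry is used. The entropy estimates are in Section \ref{s4} and the drift is in Section \ref{s5}. We prove the three theorems in Section \ref{s6}.

\section{Pesin theory}\label{s2}

Let $\Gamma$ be the group generated by $\Sigma$. It acts by homeomorphisms on
$$X^\circ:=X\setminus\bigcup_{g\in\Gamma}Z_g.$$
In this section and in Section \ref{s4}, $\mu$ is any finitely supported measure, possibly a Dirac mass, and $\nu$ is an adapted ergodic stationary measure with $\nu(X^\circ)=1$.

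\subsection{The skew product}
We use two-sided itineraries. A point of $\X:=\Sigma^\Z\times X^\circ$ is written $p=(\omega,x)$, and we set $F(p):=(\sigma\omega,f_1(x))$, where $\sigma$ is the shift. For $n\in\Z$ we write $F^np=(\sigma^n\omega,x_n)$ and $x_n=f^n_\omega(x)$. The differential of $f^n_\omega$ at $x$ is denoted by $Df^n$.

The \textbf{past} of $p$ is $((f_n)_{n\leq0},x)$ and its \textbf{future} is $((f_n)_{n\geq1},x)$. We call $(f_n)_{n\geq 1}$ its \textbf{forward itinerary}. The natural extension of $\mu^\N\otimes\nu$ is an ergodic $F$-invariant measure $m$ on $\X$, for which the forward itinerary is independent of the past \cite[Chapter I]{LQ}. We denote by $p^\eta$ the point obtained by replacing the forward itinerary of $p$ with $\eta\in\Omega$. Under $m\otimes\mu^\N$, the pairs $(p,p^\eta)$ and $(p^\eta,p)$ have the same law.

Let $H$ denote Shannon entropy. The \textbf{fiber entropy} and the \textbf{Furstenberg entropy} are
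$$h:=h_m(F)-H(\mu),\qquad I:=H(\mu)-H(f_1\mid x_1).$$
Both are non-negative. We have $I=0$ if and only if $x_1$ is independent of $f_1$, which means that $\nu$ is invariant.

By the \L{}ojasiewicz inequality, for each $f$ there is $C$ such that
\begin{equation}\label{loj}
\delta_{f^{-1}}(f(x))\geq C^{-1}\delta_f(x)^C.
\end{equation}
Moreover, the first two derivatives of $f$ and of $f^{-1}$ are bounded by $C\delta_f(x)^{-C}$ on the balls of radius $C^{-1}\delta_f(x)^C$ around $x$ and $f(x)$ respectively. So Oseledets' theorem applies.

If $\nu$ is invariant, then $m=\mu^\Z\otimes\nu$, and $F^{-1}$ is the skew product of the reflected law $\check\mu(f):=\mu(f^{-1})$. By \eqref{loj}, $\nu$ is adapted for $\check\mu$. Its exponents for $\check\mu$ are $-\lambda^-\geq-\lambda^+$, and its fiber entropy is again $h$.

We record a standard consequence of Birkhoff's theorem.

\begin{lem}\label{cob}
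Let $G$ preserve a probability measure. If $\Phi$ is finite and measurable, $\Delta$ is integrable and $\Phi\circ G-\Phi\geq\Delta$, then $\int\Delta\leq0$.
\end{lem}

Indeed, $(\Phi\circ G^n-\Phi)/n$ tends to zero in probability.

\subsection{Charts}
When $\nu$ is hyperbolic, we fix $\epsilon>0$ small compared with $1$, $\lambda^+$ and $|\lambda^-|$.

\begin{prop}\label{charts}
Assume that $\nu$ is hyperbolic. There are a constant $R>1$, a measurable function $\ell\geq1$ and a measurable family of holomorphic embeddings $\phi_p:\D_R^2\to X$ with $\phi_p(0)=x$, such that the following hold almost everywhere.
\begin{enumerate}
\item The map $\phi_p$ is $1$-Lipschitz, its inverse is $\ell(p)$-Lipschitz, and $\phi_p(\D^2)$ contains $B(x,1/\ell(p))$. We have $\ell(F^{\pm1}p)\leq e^\epsilon\ell(p)$ and $\log\ell(F^np)=o(|n|)$.
\item The map $\phi_{Fp}^{-1}f_1\phi_p$ is a holomorphic embedding of $\D^2$, of the form
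\begin{equation}\label{nf}
(u,s)\longmapsto\left(a_p\,u\,e^{sA_p(u,s)},\ b_p\,s\,e^{uB_p(u,s)}\right).
\end{equation}
Here $\log|a_p|$ and $\log|b_p|$ are $\epsilon$-close to $\lambda^+$ and $\lambda^-$, and $A_p,B_p$ have $C^1$ norm at most $\epsilon$.
\item The inverse map has the same form on $\D^2$, with multipliers $a_p^{-1}$ and $b_p^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\nu$ is adapted, the bounds following \eqref{loj} are subexponential along almost every orbit. The usual construction of Lyapunov charts thus applies \cite{KS,LQ,DT}. After rescaling by their slowly varying radius, we get holomorphic charts satisfying (1) on a large fixed bidisc. In these charts, the map and its inverse are uniformly close to diagonal linear maps.

The graph transform gives holomorphic invariant graphs $s=\gamma^u(u)$ and $u=\gamma^s(s)$. In the coordinates $(u-\gamma^s(s),s-\gamma^u(u))$, both axes are invariant. The maps induced on the axes are uniform contractions, in one time direction or the other, so Koenigs' limit linearizes them. All these changes of coordinates have uniform bounds. The first component of the map now vanishes on $\{u=0\}$ and equals $a_pu$ on $\{s=0\}$, and symmetrically for the second. This is \eqref{nf}. A last rescaling by a constant makes $A_p$ and $B_p$ small.
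\end{proof}

We put $e^u_p:=\partial_u\phi_p(0)$ and $e^s_p:=\partial_s\phi_p(0)$. These vectors span the Oseledets lines $E^u(p)$ and $E^s(p)$. For $n\in\Z$ we define $a_p^{(n)}$ and $b_p^{(n)}$ by $Df^ne^u_p=a^{(n)}_pe^u_{F^np}$ and $Df^ne^s_p=b^{(n)}_pe^s_{F^np}$.

Put $\chi:=\max(0,-\lambda^-)$. With or without hyperbolicity, there are Lyapunov charts in which the inverse maps have Lipschitz constant at most $e^{\chi+\beta/4}$, for any given $\beta>0$. This gives the following.

\begin{lem}\label{back}
Let $\beta>0$. For almost every $p$ there is $n_0(p)$ such that, if $n\geq n_0(p)$ and $0\leq j\leq n$, then $f^{-j}_\omega$ is holomorphic on $B(x,e^{-n(\chi+\beta)})$ and maps it into $B(x_{-j},e^{-n\beta/2})$.
\end{lem}

\subsection{Stable and unstable manifolds}
In the rest of this section, $\nu$ is hyperbolic. The \textbf{stable manifold} $W^s(p)$ is the set of $x'\in X^\circ$ such that $\dist(f^n_\omega(x'),x_n)$ tends to zero exponentially fast. By \eqref{nf}, this means that for large $n$ the point $f^n_\omega(x')$ lies in the \textbf{local stable disc} $\phi_{F^np}(\{0\}\times\D)$.

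Two local stable discs with the same forward itinerary coincide near any common point. Indeed, the images of the second disc shrink exponentially. They eventually stay in the charts along the orbit of the first, hence in the axis $\{u=0\}$.

The formula
$$\xi^s_p(te^s_p):=(f^n_\omega)^{-1}\phi_{F^np}(0,b^{(n)}_pt),\qquad n\text{ large},$$
defines an entire curve $\xi^s_p:E^s(p)\to X$, because a meromorphic map from a disc to $X$ is holomorphic. Outside a countable set of parameters, it is an injective immersion onto $W^s(p)$. It satisfies $f_1\circ\xi^s_p=\xi^s_{Fp}\circ Df^1$. We define $W^u(p)$ and $\xi^u_p$ in the same way.

The transition between two such parametrizations of one manifold is affine. Indeed, it is conjugate, by exponentially contracting linear maps, to transitions with subexponential distortion. In particular, $\xi^s_p$ depends only on the future of $p$, and $\xi^u_p$ only on its past.

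\subsection{Unstable conditional measures}
Disintegrate $m$ along local unstable discs in the fibers $\{\omega\}\times X$, and extend by the dynamics. This standard construction, which only uses the charts, gives a Radon measure $\nu^u_p$ on $E^u(p)$; compare \cite{BRH,LQ}. It is defined up to a scalar, and its support contains $0$. We use the following properties.
\begin{enumerate}
\item[(U1)] The measure $\nu^u_p$ depends only on the past, and $(Df^1)_*\nu^u_p=\nu^u_{Fp}$.
\item[(U2)] If $p'=(\omega,\xi^u_p(t))$, then $\nu^u_{p'}$ is the image of $\nu^u_p$ by $v\mapsto D_t\xi^u_p(v-t)$.
\item[(U3)] Given a measurable function $r>0$, there is a measurable partition $\zeta^u$ such that $\zeta^u(p)\subset\{\omega\}\times\xi^u_p(B(0,r(p)))$, and whose conditional measures are the normalized restrictions of the $\nu^u_p$ to the atoms.
\end{enumerate}
The first assertion of (U1) holds because both the unstable manifolds and the conditional measure of $m$ on $\{\omega\}\times X$ are determined by $(f_n)_{n\leq0}$. We fix an invariant set of full measure on which the pointwise statements of this section hold, and call its points \textbf{regular}.

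Let $V(p)\subset E^u(p)$ be the group of translations which preserve $\nu^u_p$ up to a scalar.

\begin{lem}\label{V}
Almost surely, $V(p)$ is a real vector space of constant dimension $d\in\{0,1,2\}$, and its elements preserve $\nu^u_p$ exactly.
\end{lem}

\begin{proof}
The group $V(p)$ is closed and equivariant. If it is disconnected, the distance from $0$ to its other components is finite and positive. Along the orbit, this distance is multiplied by $\Vert Df^n|_{E^u}\Vert\to\infty$, which contradicts Poincar\'e recurrence. The logarithm of the scalar factor is a linear form on $V(p)$. Its norm is divided by the same quantity, so it vanishes. The dimension is constant by ergodicity.
\end{proof}

\subsection{Tangencies}
The next lemma is a variant of \cite[Lemma 6.4]{BLS}. Its use for stable directions is due to Cantat--Dujardin \cite{CD}.

\begin{lem}\label{tang}
Let $D\subset X$ be an embedded holomorphic disc and let $B\subset D$. For each $x\in B$, let $D_x$ be an embedded holomorphic disc tangent to $D$ at $x$, whose germ at $x$ differs from that of $D$. Assume that any two discs $D_x$ coincide near their common points. Then $B$ is countable.
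\end{lem}

\begin{proof}
Take local coordinates $(z,w)$ with $D=\{w=0\}$. Each $D_x$ contains a graph $w=\gamma_x(z)$ through $x$, with $|\gamma_x|<1/4$, over a disc $U\ni x$ with rational center and radius. Suppose that $B$ is uncountable. Then uncountably many points share the same $U$. By separability, we find among them distinct points $x_j\to x$.

Put $\gamma:=\gamma_x$ and $v_j:=\gamma-\gamma_{x_j}$. For large $j$, we have $v_j(x_j)=\gamma(x_j)\neq0$, so $v_j$ has no zero in $U$. Harnack's gradient estimate for the positive harmonic function $-\log|v_j|$ gives $|v_j'/v_j|\leq -C\log|v_j|$ at $x_j$. At this point $v_j=\gamma$ and $v_j'=\gamma'$. As $\gamma$ has a zero of finite order at $x$, we get $|x_j-x|^{-1}\leq-C'\log|x_j-x|$, which is absurd.
\end{proof}

\section{Growth of entire curves}\label{s3}

In this section, $\mu$ is non-elementary, and $\nu$ is an adapted, Zariski diffuse, ergodic stationary measure.

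\subsection{The characteristic function}
Embed $X$ in a projective space. Let $L$ be the hyperplane class and $\kappa$ the Fubini--Study form. The characteristic of a non-constant entire curve $\xi:\C\to X$ is
$$T(\xi,r):=\int_0^r\frac{dt}{t}\int_{\D_t}\xi^*\kappa.$$
It increases to infinity with $r$. The \textbf{order} of $\xi$ is $\limsup\log T(\xi,r)/\log r$. If $\xi$ is rational, then $T(\xi,r)\sim\deg(\xi)\log r$. Below, intersection numbers of pullbacks of $L$ are computed on a common resolution.

\begin{lem}\label{fmt}
\begin{enumerate}
\item For $f\in\Bir(X)$, there is $C\geq2$ such that, whenever $\xi(0)=x\notin Z_f$ and $r>0$,
$$T(f\xi,r)\leq CT(\xi,r)+\psi(x),\qquad T(\xi,r)\leq CT(f\xi,r)+\psi(x),$$
where $\psi:=C(1-\log\delta_f)$.
\item Let $g,g'\in\Bir(X)$ and let $M\geq1$ be an integer such that
\begin{equation}\label{siu}
\langle g^*L,g'^*L\rangle\geq M\langle g^*L+g'^*L,L\rangle.
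\end{equation}
If $\xi(0)$ lies outside some algebraic curve depending only on $(g,g',M)$, then
$$M\,T(\xi,r)\leq T(g\xi,r)+T(g'\xi,r)+O(1).$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) We can represent $f$ by finitely many tuples $Q$ of homogeneous polynomials, with no common zero outside $Z_f$. Let $\hat\xi$ be a nowhere vanishing lift of $\xi$ in homogeneous coordinates. By Jensen's formula, $T(\xi,r)$ is the mean of $\log\Vert\hat\xi\Vert$ on the circle of radius $r$, minus its value at $0$. The same expression for $Q\circ\hat\xi$ is an upper bound for $T(f\xi,r)$. Hence
$$T(f\xi,r)\leq\deg(Q)\,T(\xi,r)+C-\log\frac{\Vert Q(\hat\xi(0))\Vert}{\Vert\hat\xi(0)\Vert^{\deg Q}}.$$
We choose the best $Q$ and apply the \L{}ojasiewicz inequality. For the second estimate, we apply the first to $f^{-1}$ and use \eqref{loj}.

(2) Work on a smooth surface on which $g$ and $g'$ are morphisms. Siu's criterion \cite[Theorem 2.2.15]{Laz} says that if $A$ and $B$ are nef and $A^2>2\langle A,B\rangle$, then $A-B$ is big. By \eqref{siu}, it applies to $A=g^*L+g'^*L$ and $B=ML$. Some multiple $j(A-B)$ thus has a non-zero section $s$. We normalize it by $\sup\Vert s\Vert=1$, for the metric with curvature $j(g^*\kappa+g'^*\kappa-M\kappa)$. Jensen's formula for $\log\Vert s\circ\xi\Vert$ gives
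$$j\big(T(g\xi,r)+T(g'\xi,r)-M\,T(\xi,r)\big)\geq\log\Vert s(\xi(0))\Vert.$$
The right hand side is finite when $\xi(0)$ is outside a curve.
\end{proof}

We fix a constant $C$ and a function $\psi\in L^1(\nu)$ for which (1) holds for every $f\in\Sigma$.

\subsection{Random walk on the Picard--Manin space}
We apply \cite[Theorems 1.1 and 1.2]{MT} to the action on the Picard--Manin space \cite{Ca}, as in \cite[Theorem 3.2]{N2}. Put $d_n(\omega):=\langle(f^n_\omega)^*L,L\rangle$. Almost surely, $\frac1n\log d_n(\omega)$ tends to a constant $2c>0$, and $(f^n_\omega)^*L/d_n(\omega)$ converges in norm to an isotropic class $\theta_\omega$. The law of $\theta_\omega$ has no atom.

\begin{lem}\label{mt}
Let $M_n:=\lceil e^{cn}\rceil$. Let $\pi_n$ be the probability that \eqref{siu} fails for $(f^n_\omega,f^n_{\omega'},M_n)$, where $\omega$ and $\omega'$ are independent. Then $\pi_n\to0$.
\end{lem}

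\begin{proof}
Divide \eqref{siu} by $d_n(\omega)d_n(\omega')$. Almost surely, the right hand side tends to $0$ and the left hand side tends to $\langle\theta_\omega,\theta_{\omega'}\rangle$. This number is positive because the two boundary points are distinct.
\end{proof}

\subsection{Equivariant families of entire curves}

\begin{prop}\label{nofamily}
Let $\tilde\nu$ be an ergodic $\mu$-stationary probability measure on $\PP(TX)$ which projects to $\nu$, and such that
$$\iint\log\Vert D_xf|_E\Vert\,d\mu(f)\,d\tilde\nu(x,E)\leq0.$$
There is no measurable family of entire curves $\xi_y$, defined for $\tilde\nu$-almost every $y=(x,E)$, with the following properties:
\begin{enumerate}
\item $\xi_y(0)=x$ and $\xi_y'(0)$ is a unit vector of $E$;
\item $\xi_y$ has finite order and is injective outside a countable set;
\item for $f\in\Sigma$, the maps $f\xi_y$ and $\xi_{fy}$ parametrize the same germ of curve near $0$.
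\end{enumerate}
\end{prop}

\begin{proof}
Suppose that such a family exists. The irreducible germs of curves in $X$ form a Hausdorff one-dimensional complex manifold, whose charts are given by normalization. Let $S_y$ be the connected component containing the germ of $\xi_y$ at $0$. The curve $\xi_y$ lifts to a holomorphic map $\C\to S_y$. This lift is open, and injective outside a countable set, so it is injective. By uniformization, $S_y$ is $\C$ or $\PP^1$, and the second case occurs exactly when $\xi_y$ is rational.

The same applies to $f\xi_y$, which lifts to $S_{fy}$. Hence $f\xi_y$ and $\xi_{fy}$ differ by a linear change of variable in the first case, and by a M\"obius transformation in the second. By ergodicity, one of the two cases holds almost everywhere.

Suppose first that the curves are rational. Since $\nu$ is Zariski diffuse, Lemmas \ref{fmt} and \ref{mt} show that
$$M_n\deg(\xi_y)\leq\deg(\xi_{f^n_\omega y})+\deg(\xi_{f^n_{\omega'}y})$$
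with probability at least $1-\pi_n$. By stationarity, the three degrees have the same law on the positive integers. This is impossible for large $n$.

In the remaining case, we have
$$T(f^n_\omega\xi_y,r)=T(\xi_{f^n_\omega y},e^{\alpha}r),\qquad \alpha:=\log\Vert Df^n|_E\Vert.$$
By Lemma \ref{fmt}.(1) and ergodicity, the order of $\xi_y$ is constant. Fix $\rho$ larger than this constant. For $S>0$, put
$$\varphi_S(y,s):=\min\big(\log(1+T(\xi_y,e^s)),\rho S\big),\qquad \Phi_S(y):=\frac1S\int_0^S\varphi_S(y,s)\,ds.$$
Fix a large $n$, write $g=f^n_\omega$, and set
$$\Delta_S(\omega,y):=\frac1S\int_0^S\big(\varphi_S(gy,s+\alpha)-\varphi_S(y,s)\big)\,ds.$$
By Lemma \ref{fmt}.(1), $|\Delta_S|$ is bounded by the integrable function $\sum_{j<n}\log(C+\psi(x_j))$, which does not depend on $S$. The function $\varphi_S$ is non-decreasing in $s$ and takes values in $[0,\rho S]$, so
$$\Phi_S(gy)-\Phi_S(y)\geq\Delta_S-\rho\max(\alpha,0).$$
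Lemma \ref{cob} and the $L^1$ ergodic theorem give, uniformly in $S$,
\begin{equation}\label{upper}
\iint\Delta_S\,d\mu^\N d\tilde\nu\leq\rho\iint\max(\alpha,0)\,d\mu^\N d\tilde\nu=o(n).
\end{equation}

Now fix a typical $y$. There are finitely many possible $g$, so $x$ avoids the corresponding curves of Lemma \ref{fmt}.(2). By the choice of $\rho$, the truncation plays no role in $\Delta_S$ when $S$ is large. The integrand is then
$$\log\frac{1+T(g\xi_y,e^s)}{1+T(\xi_y,e^s)}.$$
For large $s$, it is at least $-n\log C-1$ for every $g$. Call $g$ bad at $s$ if it is at most $\log(M_n/3)$. When $s$ is large, Lemma \ref{fmt}.(2) shows that two bad maps cannot satisfy \eqref{siu} with $M=M_n$. So $g$ is bad with probability at most $\sqrt{\pi_n}$, and
$$\liminf_{S\to\infty}\int\Delta_S(\omega,y)\,d\mu^\N(\omega)\geq(1-\sqrt{\pi_n})\log(M_n/3)-\sqrt{\pi_n}(n\log C+1).$$
The right hand side is $cn+o(n)$ and does not depend on $y$. By Fatou's lemma, this contradicts \eqref{upper}.
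\end{proof}

\subsection{Stable manifolds depend on the itinerary}

\begin{lem}\label{order}
For any adapted hyperbolic measure as in Section \ref{s2}, the curves $\xi^s_p$ almost surely have finite order.
\end{lem}

\begin{proof}
Use the coordinates given by the vectors $e^s_p$. Since the charts are $1$-Lipschitz, $T(\xi^s_{F^np},1)$ is bounded. Moreover $\psi(x_j)=o(j)$. Lemma \ref{fmt}.(1) gives
$$T(\xi^s_p,|b^{(n)}_p|^{-1})\leq C^nT(\xi^s_{F^np},1)+\sum_{j<n}C^j\psi(x_j)=O(nC^n).$$
The order is thus at most $\log C/|\lambda^-|$.
\end{proof}

\begin{cor}\label{contact}
Assume that $\nu$ is hyperbolic. There is an integer $k\geq1$ such that, for $m\otimes\mu^\N$-almost every $(p,\eta)$, the local stable discs of $p$ and $p^\eta$ meet at $x$ with multiplicity exactly $k$.
\end{cor}

\begin{proof}
Let $J_k(\omega,x)$ be the $k$-jet at $x$ of the stable manifold, viewed as an unparametrized curve. We claim that its law given $x$ is almost surely a Dirac mass, or almost surely non-atomic. Put
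$$w(\omega,x):=\mu^\N\{\eta\mid J_k(\eta,x)=J_k(\omega,x)\}.$$
By equivariance, $w\circ F^n$ is the probability of the same event, given that $\eta$ starts with $f_1,\dots,f_n$. By martingale convergence, it tends to $1$ almost everywhere on $\{w>0\}$. Recurrence forces $w\in\{0,1\}$, and ergodicity proves the claim.

If all these laws were Dirac masses, the germ of the stable manifold would depend only on $x$. We could then select measurably one of its parametrizations $\xi^s_p$. By Lemma \ref{order}, this would contradict Proposition \ref{nofamily} for the lift of $\nu$ to the graph of $E^s$. We let $k$ be the least integer for which the law of $J_k$ is non-atomic.
\end{proof}

\section{Entropy estimates}\label{s4}

We return to the setting of Section \ref{s2}. We prove the inequalities of Ledrappier--Young type that we need, since our maps have singularities. For a partition $\mathcal R$ of $\X$, we write $\mathcal R_i^j:=\bigvee_{n=i}^jF^{-n}\mathcal R$.

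\subsection{Upper bound}

\begin{lem}\label{code}
Let $\mathcal R$ be a countable partition with finite entropy. Assume that the conditional law of $x$ given $\mathcal R_0^\infty$ is almost surely carried by countably many $C^1$ submanifolds of real dimension at most $D$. Then $h+I\leq D\chi$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be a finite partition of $X$ with $\nu$-negligible boundary. Let $\mathcal Q$ be the partition of $\X$ by the values of $f_1$ and $\mathcal A(x)$, and put $\mathcal P:=\mathcal Q\vee\mathcal R$. The mutual information of $\mathcal Q_0^{n-1}$ and $\mathcal R_n^\infty$ is at most that of $\mathcal P_0^{n-1}$ and $\mathcal P_n^\infty$. The latter equals $H(\mathcal P_0^{n-1})-nh_m(F,\mathcal P)=o(n)$.

Fix $\beta>0$ and put $r_n:=e^{-n(\chi+\beta)}$. Let $\mathcal D_n$ be the Voronoi partition of a maximal $r_n/3$-separated subset of $X$. By the above and by invariance,
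$$n\,h_m(F,\mathcal Q)\leq H(\mathcal D_n(x)\mid\mathcal R_0^\infty)+H(\mathcal Q_0^{n-1}\mid\mathcal D_n(x_n))+o(n).$$
There are $O(r_n^{-4})$ cells, and a compact piece of a $D$-dimensional submanifold meets $O(r_n^{-D})$ of them. By dominated convergence, the first term is at most $nD(\chi+\beta)+o(n)$.

For the second term, we reveal in turn $\mathcal A(x_n),f_n,\mathcal A(x_{n-1}),\dots,f_1,\mathcal A(x_0)$. Knowing $\mathcal D_n(x_n)$ and $f_{j+1},\dots,f_n$, we guess $\mathcal A(x_j)$ by pulling back the center of the cell. By Lemma \ref{back}, the guess is right unless $n<n_0(F^np)$, or $x_j$ is $e^{-n\beta/2}$-close to the boundary of $\mathcal A$. The probability of error tends to zero uniformly in $j$. By Fano's inequality, the variables $\mathcal A(x_j)$ contribute $o(n)$ in total. Each $f_j$ contributes at most $H(f_j\mid\mathcal A(x_j))=H(f_1\mid\mathcal A(x_1))$. We obtain
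$$h_m(F,\mathcal Q)\leq D(\chi+\beta)+H(f_1\mid\mathcal A(x_1)).$$
We conclude by letting $\beta\to0$, and by refining $\mathcal A$ so that its diameter tends to zero.
\end{proof}

The trivial partition gives a form of the invariance principle \cite{Cr}.

\begin{cor}\label{inv}
If $\lambda^-\geq0$, then $h=0$ and $\nu$ is invariant.
\end{cor}

\subsection{The hyperbolic case}
Let $\X_0$ be a set of regular points of full measure. We say that $x'\in W^s(p)\setminus\{x\}$ is a \textbf{partner} of $p$ in $\X_0$ if some point $p'=(\omega',x')\in\X_0$ has the same forward itinerary as $p$. The set of partners depends only on the future of $p$.

\begin{prop}\label{entropy}
Assume that $\nu$ is hyperbolic.
\begin{enumerate}
\item We have $h\geq d\lambda^+$.
\item If the partners in $\X_0$ of almost every point lie in countably many $C^1$ submanifolds of real dimension at most $D$, then $h+I\leq D|\lambda^-|$.
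\end{enumerate}
\end{prop}

\begin{proof}
We use Ma\~n\'e's partition \cite{Ma}. Choose $\ell_0$ such that $\Lambda:=\{\ell\leq\ell_0\}$ has positive measure, and let $C_1>1$ be a Lipschitz constant for the maps \eqref{nf}. Cut the set of points of $\Lambda$ with return time $j$ into $e^{O(j)}$ pieces, whose projections to $X$ have diameter less than $\ell_0^{-1}C_1^{-j}$. Add the complement of $\Lambda$, and refine by the value of $f_1$. The resulting partition $\mathcal R$ has finite entropy, because the return time is integrable.

Let $j_0(p)\geq0$ be the first entry time of $p$ in $\Lambda$. By construction, if $p'\in\mathcal R_0^n(p)$, then $x'_j\in\phi_{F^jp}(\D^2)$ for $j_0\leq j\leq n$. In particular, if $p'\in\mathcal R_0^\infty(p)$, then $p'$ has the same forward itinerary as $p$, and $x'\in W^s(p)$. So (2) follows from Lemma \ref{code}.

For (1), choose $\zeta^u$ in (U3) so fine that the first $j_0(p)$ images of $\zeta^u(p)$ lie in the local unstable discs. A point $\xi^u_p(te^u_p)$ of $\zeta^u(p)\cap\mathcal R_0^n(p)$ then satisfies $|a^{(n)}_pt|\leq1$. Invariance by $V(p)$ gives $\nu^u_p(B(0,r))=O(r^d)$. So the conditional measure of $\mathcal R_0^n(p)$ is at most $e^{-nd\lambda^++o(n)}$. Since $\zeta^u$ determines the itinerary, Fatou's lemma yields
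$$H(\mathcal R_0^n)\geq nH(\mu)+H(\mathcal R_0^n\mid\zeta^u)\geq nH(\mu)+nd\lambda^+-o(n).\qedhere$$
\end{proof}

\section{Exponential drift}\label{s5}

We work under the assumptions of Theorem \ref{A}, with $k$ given by Corollary \ref{contact}. For almost every $(q,\eta)$, the first coordinate of $\phi_{q^\eta}^{-1}\phi_q(0,s)$ is $c(q,\eta)s^k+O(s^{k+1})$, with $c(q,\eta)\neq0$. We define
$$\Pi_{q,\eta}:E^s(q)\longrightarrow E^u(q),\qquad \Pi_{q,\eta}(se^s_q):=c(q,\eta)s^ke^u_{q^\eta}.$$
When $k=1$, this is the projection on $E^u(q)$ parallel to $E^s(q^\eta)$. Angles are always taken between real subspaces of one complex line, so they are preserved by complex linear isomorphisms.

\subsection{Pairs of close orbits}
Let $C_0$ be a large constant, depending only on $k$ and $\lambda^\pm$. Two regular points $p,p'$ form an \textbf{$N$-pair} along a set $J\subset[-C_0N,C_0N]$ of $N$ consecutive integers if the following hold. Their itineraries agree at all indices larger than $\min J-N$. Moreover, for $j\in J$,
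$$x'_j=\phi_{F^jp}(u_j,s_j),\qquad e^{-C_0N}\leq|s_j|\leq e^{-N/C_0},\qquad|u_j|\leq|s_j|^{k+1}.$$
We call $w_j:=s_je^s_{F^jp}$ the \textbf{displacement} at time $j$.

\begin{lem}\label{pairs}
\begin{enumerate}
\item Assume that $p,p'$ have the same forward itinerary, and that $x'=\xi^s_p(w)$ with $w\neq0$. For all large $N$, they form an $N$-pair along $[N,2N)$, and $w_j=Df^jw$.
\item Assume that $p,p'$ have the same two-sided itinerary, and that $x'=\phi_p(u,s)$ with $|u|<1/2$ and $s\neq0$ small. They form an $N$-pair with $N\asymp\log(1/|s|)$, and $w_j=(1+O(|u|))Df^j(se^s_p)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part follows from the definition of $\xi^s_p$. For the second, iterate \eqref{nf} backwards, up to the last time $-n$ at which $|s_{-n}|\leq1/2$. We have $n\asymp\log(1/|s|)$. Put $N:=\lfloor n/C_2\rfloor$ and $J:=[-n+N,-n+2N)$. For $j\in J$, we have
$$e^{-3N|\lambda^-|}\leq|s_j|\leq e^{-N|\lambda^-|/2},\qquad |u_j|\leq e^{-(n-2N)\lambda^+/2}.$$
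This gives an $N$-pair if $C_2$, and then $C_0$, are large enough. Finally, $s_j=b^{(j)}_ps\exp(O(\sum_i|u_i|))$, and the sum is $O(|u|)$.
\end{proof}

The goal of this section is the following statement.

\begin{prop}\label{drift}
For every $\beta\in(0,1)$, there are an integer $N_0$ and a set $G_\beta$ with $m(G_\beta)>1-\beta$, which have the following property. Suppose that $p,p'\in G_\beta$ form an $N$-pair along $J$, with $N\geq N_0$. Then $d\geq1$, and for at least $(1-\beta)N$ indices $j\in J$, the point $q=F^jp$ satisfies
$$\mu^\N\left\{\eta\mid\angle\big(\Pi_{q,\eta}(w_j),V(q)\big)\leq\beta\right\}\geq1-\beta.$$
\end{prop}

\subsection{Time change}
Put $c_1:=\lambda^+/2$. The norm
$$\Vert v\Vert_p:=\sup_{j\geq0}e^{c_1j}\Vert Df^{-j}v\Vert$$
on $E^u(p)$ depends only on the past. Let $\alpha_n(p)$ be the logarithm of the norm of $Df^n|_{E^u}$ for these norms. Since $\Vert Df^1v\Vert_{Fp}=\max(\Vert Df^1v\Vert,e^{c_1}\Vert v\Vert_p)$, the function $\alpha_1$ is integrable and $\alpha_1\geq c_1$. For $\tau\in\R$, we set
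$$n(p,\tau):=\min\{n\in\Z\mid\alpha_n(p)>\tau\},\qquad F_\tau(p):=F^{n(p,\tau)}(p).$$

\begin{lem}\label{times}
Let $\beta>0$, and let $K\subset\X$ have measure close enough to $1$. For almost every $p$, there is a set $\mathcal T(p)\subset\R$, depending measurably on $p$, with the following properties.
\begin{enumerate}
\item For large $R$, the set $[-R,R]\setminus\mathcal T(p)$ has length at most $\beta R$.
\item If $q=F^jp$, $\tau\geq0$ and $\tau+\alpha_j(p)\in\mathcal T(p)$, then
$$F_\tau(q)\in K\qquad\text{and}\qquad\mu^\N\{\eta\mid F_\tau(q^\eta)\in K\}\geq1-\beta.$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\hat\X:=\{(q,t)\mid-\alpha_1(F^{-1}q)\leq t<0\}$, with the normalized measure $\hat m$ induced by $m\otimes dt$. The suspension flow
$$\Psi_R(q,t):=\big(F_{t+R}(q),\ t+R-\alpha_{n(q,t+R)}(q)\big)$$
preserves $\hat m$ and is ergodic. Let $B\subset\hat\X$ be the set where $q\notin K$. Its measure is small, since $\alpha_1$ is integrable.

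Let $\mathcal G_R$ be the $\sigma$-algebra generated by the past and the coordinate $t$ of the point $\Psi_{-R}(z)$. The function $\alpha_1\circ F^{-1}$ depends only on the past. Therefore $\mathcal G_R$ decreases with $R$, and
$$\mathbb E(\mathbf 1_B\mid\mathcal G_R)(\Psi_R(q,t))=\mu^\N\{\eta\mid F_{t+R}(q^\eta)\notin K\}.$$
Let $E$ be the set of points outside $B$ where this function is at most $\beta$ for all rational $R\geq0$. Doob's maximal inequality gives $\hat m(E)\geq1-(1+\beta^{-1})\hat m(B)$.

Define $\mathcal T(p)$ as the set of $\tau$ such that $(F_\tau(p),\tau-\alpha_{n(p,\tau)}(p))\in E$. Property (1) follows from Birkhoff's theorem for $\Psi$. For (2), choose $t\in[-c_1,0)$ such that $R=\tau-t$ is rational, and note that $\Psi_R(q,t)\in E$.
\end{proof}

\subsection{The drift}
By Lusin's theorem, there are compact sets $K$ of regular points, of measure arbitrarily close to $1$, such that $\ell(p)$, $\phi_p$, $\Vert\cdot\Vert_p$, $\nu^u_p$ and $V(p)$ are continuous on $F^i(K)$ for each $i\in\Z$. Here measures are normalized by a fixed bump function centered at $0$.

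\begin{lem}\label{local}
Fix such a set $K$ and $c_0>0$. There is $\rho>0$ with the following property. Consider a sequence of tuples $(q,q',\eta,\tau,\tau')$, whose index we omit, such that:
\begin{enumerate}
\item $q$ and $q'$ have the same forward itinerary, and $\dist(q,q')\to0$ in $\X$;
\item $q'$ lies over $x'=\phi_q(u,s)$, with $s\neq0$ and $|u|\leq|s|^{k+1}$;
\item $c(q,\eta)$ is defined and $|c(q,\eta)|\geq c_0$;
\item $\tau$ and $\tau'$ are within distance $1$ of $\log(\rho/|s|^k)$;
\item for $(r,r')=(q,q')$ and for $(r,r')=(q^\eta,q'^\eta)$, the points $r$, $r'$, $F_\tau(r)$ and $F_{\tau'}(r')$ lie in $K$.
\end{enumerate}
Then $d\geq1$ and $\angle(\Pi_{q,\eta}(se^s_q),V(q))\to0$.
\end{lem}

\begin{proof}
We may pass to subsequences freely. Implicit constants depend on $K$ and $c_0$, but not on $\rho$. Let $(r,r')$ be either pair in (5), and put $n:=n(r,\tau)$. Since $r$ and $F^nr$ lie in $K$,
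$$|a^{(n)}_r|\asymp e^\tau\asymp\rho|s|^{-k}.$$
In particular $n\to\infty$.

\emph{Step 1: the orbit of $r'$.} Let $(u_i,s_i)$ be the coordinates of $F^ir'$ in the chart of $F^ir$. We have $|s_0|=O(|s|)$. If $r=q$, then $a^{(n)}_ru_0\to0$ by (2). If $r=q^\eta$, the change of charts has uniform bounds near $0$, so (2) and (3) give
\begin{equation}\label{initial}
u_0e^u_r=(1+o(1))\,\Pi_{q,\eta}(se^s_q),\qquad|a^{(n)}_ru_0|\asymp\rho.
\end{equation}
Choose $\rho$ so small that $|a^{(n)}_ru_0|\leq1/4$. By induction using \eqref{nf}, the orbit stays in $\frac12\D^2$ up to time $n$, and for $i\leq n$,
$$|s_i|\leq e^{i\lambda^-/2}|s_0|,\qquad u_i=(1+O(|s_0|))\,a^{(i)}_ru_0.$$
We may thus assume that $(u_n,s_n)\to(t,0)$. Here $t=0$ if $r=q$, and $t\neq0$ if $r=q^\eta$.

\emph{Step 2: tangent vectors.} Let $(v_i,v'_i)$ be the coordinates of $Df^ie^u_{r'}$ in the same charts. By continuity on $K$, $(v_0,v_0')\to(1,0)$. Put $\sigma_i:=|v_i'/v_i|$. Differentiating \eqref{nf}, we find
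$$v_{i+1}=a_{F^ir}\big(1+O(|s_i|+\sigma_i)\big)v_i,\qquad\sigma_{i+1}\leq e^{-\lambda^+}\sigma_i+O(|s_i|).$$
Hence $\sum_{i\leq n}(|s_i|+\sigma_i)\to0$, and
\begin{equation}\label{vector}
Df^ne^u_{r'}=a^{(n)}_r\big(\partial_u\phi_{F^nr}(u_n,s_n)+o(1)\big).
\end{equation}

\emph{Step 3: limit points.} By \eqref{vector}, $\Vert Df^ne^u_{r'}\Vert\asymp e^\tau$. The same estimate holds at time $n':=n(r',\tau')$, by (4) and (5). On $K$, Proposition \ref{charts} shows that $\Vert Df^i|_{E^u}\Vert$ tends uniformly to $\infty$ as $i\to+\infty$, and to $0$ as $i\to-\infty$. Since $F^{n'}r'\in K$, the integer $n-n'$ is bounded. We assume that it is a constant $i$.

We may then assume that $F^nr\to y\in K$ and $F^nr'\to y'\in F^i(K)$. As $n\to\infty$, the regular points $y$ and $y'$ have the same two-sided itinerary. Moreover, $y'$ lies over $\phi_y(t,0)=\xi^u_y(te^u_y)$.

\emph{Step 4: comparison of the two branches.} Let $\varsigma$ and $\varsigma'$ be the measures on $\C$, defined up to scalars, obtained by pulling back $\nu^u_q$ and $\nu^u_{q'}$ by the maps
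$$z\mapsto ze^{-\tau}e^u_q\qquad\text{and}\qquad z\mapsto ze^{-\tau}e^u_{q'}.$$
By (U1), we have $\nu^u_r=\nu^u_q$ and $\nu^u_{r'}=\nu^u_{q'}$. So these measures can be computed along either branch.

The scalars $e^u_q/e^u_r$ and $e^u_{q'}/e^u_{r'}$ have a common non-zero limit, by continuity on $K$. By \eqref{vector}, there is $\gamma\in\C^*$ such that, along the branch $(r,r')$,
$$e^{-\tau}Df^ne^u_q\longrightarrow\gamma e^u_y,\qquad e^{-\tau}Df^ne^u_{q'}\longrightarrow\gamma\,\partial_u\phi_y(t,0).$$
By equivariance and continuity, $\varsigma$ converges to the pullback $\varsigma_\infty$ of $\nu^u_y$ by $z\mapsto z\gamma e^u_y$. By (U2), $\varsigma'$ converges to the translate of $\varsigma_\infty$ by $-t/\gamma$.

The branch $r=q$, where $t=0$, shows that $\varsigma$ and $\varsigma'$ have the same limit. The branch $r=q^\eta$ then shows that $te^u_y$ is a non-zero element of $V(y)$. Thus $d\geq1$. Along this branch, $Df^n\Pi_{q,\eta}(se^s_q)\to te^u_y$ by \eqref{initial}, and $Df^nV(q)=V(F^nr)\to V(y)$. As $Df^n$ preserves angles in $E^u$, the lemma follows.
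\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
Fix $\beta_1$ much smaller than $\beta$. Choose $K$ as above, so large that Lemma \ref{times} holds with $\beta_1$. Let $K'$ be the set of $q\in K$ such that
$$\mu^\N\{\eta\mid q^\eta\in K\text{ and }|c(q,\eta)|\geq c_0\}\geq1-\beta_1.$$
If $K$ is large and $c_0$ is small, then $m(K')>1-\beta_1/4$. Take $\rho$ from Lemma \ref{local}.

By the theorems of Birkhoff and Egorov, there is a set $G_\beta$ of measure larger than $1-\beta$ on which the following hold for all large $R$, uniformly:
\begin{itemize}
\item the estimate of Lemma \ref{times}.(1);
\item at most $\beta_1R$ integers $|j|\leq R$ satisfy $F^jp\notin K'$;
\item $|\alpha_j(p)|\leq2R\int\alpha_1$ for $|j|\leq R$.
\end{itemize}

Consider an $N$-pair in $G_\beta$, with $N$ large. For $j\in J$, the numbers $\tau_j:=\log(\rho/|s_j|^k)$ are increasing and larger than $1$. So the numbers $\tau_j+\alpha_j(p)$ are $c_1$-separated. They are $O(N)$, with a constant independent of $\beta_1$. Hence all but $O(\beta_1N)$ of them are within distance $1$ of $\mathcal T(p)$. The same holds for $p'$.

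Thus, for all but $O(\beta_1N)$ indices $j$, the points $q=F^jp$ and $q'=F^jp'$ lie in $K'$, and there are $\tau,\tau'$ within distance $1$ of $\tau_j$ to which Lemma \ref{times}.(2) applies. For $\eta$ outside a set of measure $4\beta_1$, conditions (2)--(5) of Lemma \ref{local} then hold. Moreover, $\dist(q,q')\to0$ uniformly as $N\to\infty$. If the proposition failed for arbitrarily large $N$, we would get a sequence contradicting that lemma.
\end{proof}

\section{Rigidity of stationary measures}\label{s6}

\subsection{Setup}
Let $\mu$ and $\nu$ be as in Theorem \ref{A}. By the Borel--Cantelli lemma, almost every point belongs to $G_{2^{-i}}$ for all large $i$. We fix an invariant Borel set $\X_0$ of full measure, made of regular points with this property.

\begin{lem}\label{pos}
We have $h+I>0$.
\end{lem}

\begin{proof}
We may assume that $I=0$, so that $\nu$ is invariant. The reflected law $\check\mu$ is non-elementary. Hence Section \ref{s5} also applies to $F^{-1}$, with the same charts and with the axes exchanged. We mark the corresponding objects with a check.

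The set $G_{1/4}\cap\check G_{1/4}$ meets some fiber $\{\omega\}\times X$ in a set of positive $\nu$-measure. This set is uncountable, so it contains a point $p$ together with other points $(\omega,\phi_p(u,s))$ arbitrarily close to $p$. One of $u$ and $s$ is non-zero. Lemma \ref{pairs}.(2) and Proposition \ref{drift} give $d\geq1$ or $\check d\geq1$. In both cases, Proposition \ref{entropy}.(1) gives $h>0$.
\end{proof}

\subsection{Stable directions}

\begin{prop}\label{k1}
We have $k=1$ and $d\geq1$, and almost every point has a partner in $\X_0$.
\end{prop}

\begin{proof}
Suppose that $k\geq2$. By Fubini's theorem, there are $\eta\in\Omega$ and a set $\X_1$ of full measure such that, for $p'\in\X_1$, the local stable discs of $p'$ and $p'^\eta$ are defined, tangent and distinct at $x'$. Fix $p$, and cover $W^s(p)$ by countably many embedded discs of the curve $\xi^s_p$. At each partner $x'$ of $p$ in $\X_1$, this curve is tangent to a local stable disc with forward itinerary $\eta$, and differs from it. By Lemma \ref{tang}, $p$ has countably many partners in $\X_1$. Proposition \ref{entropy}.(2) with $D=0$ then contradicts Lemma \ref{pos}. So $k=1$.

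The set of points with a partner in $\X_0$ is analytic and invariant. If it were negligible, Proposition \ref{entropy}.(2) would again give $h+I=0$. It thus has full measure. Lemma \ref{pairs}.(1) and Proposition \ref{drift} then give $d\geq1$.
\end{proof}

This proves Theorem \ref{A}.(1).

\subsection{Totally real planes}

\begin{prop}\label{plane}
Assume that $d=1$. There is an equivariant field of real lines $V^s(p)\subset E^s(p)$, depending only on the future, such that the following hold almost surely.
\begin{enumerate}
\item The partners of $p$ in $\X_0$ lie in $\xi^s_p(V^s(p))$.
\item $\Pi_{p,\eta}V^s(p)=V(p)$.
\item The totally real plane $P:=V(p)\oplus V^s(p)$ depends only on $x$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\xi^s_p(w)$ and $\xi^s_p(w')$ be two partners of $p\in\X_0$, and let $\beta=2^{-i}$ be small. Apply Proposition \ref{drift} to both pairs along $[N,2N)$. We find a common index $j$ and a common itinerary $\eta$ such that the complex linear isomorphism $\Pi_{F^jp,\eta}\circ Df^j$ sends both $w$ and $w'$ within angle $\beta$ of the line $V(F^jp)$. Thus $\angle(\R w,\R w')\leq2\beta$. As $\beta$ is arbitrary, the partners of $p$ determine a single real line $V^s(p)$. It is measurable and equivariant, and it depends only on the future. This gives (1).

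By Proposition \ref{drift} and Birkhoff's theorem, the set of $q$ such that
$$\mu^\N\{\eta\mid\angle(\Pi_{q,\eta}V^s(q),V(q))\leq\beta\}\geq1-\beta$$
has measure at least $1-\beta$. Letting $\beta\to0$, we get (2).

Take $w\in V^s(p)$ non-zero. By (2), the vector $w-\Pi_{p,\eta}w$ lies in $P(p)\cap E^s(p^\eta)$. Its projection on $E^u(p)$ parallel to $E^s(p)$ is $-\Pi_{p,\eta}w$, which spans $V(p)$. Applying (2) with $p$ and $p^\eta$ exchanged, we see that this vector spans $V^s(p^\eta)$. Hence $P(p)$ contains $V^s(p^\eta)$ for almost every $\eta$. These lines depend only on $(\eta,x)$, and two of them are almost surely distinct since $k=1$. They span $P(p)$, which proves (3).
\end{proof}

Propositions \ref{k1} and \ref{plane} give Theorem \ref{A}.(2). For both values of $d$, the partners of a point lie in countably many submanifolds of dimension $d$. Proposition \ref{entropy} therefore gives Theorem \ref{A}.(3).

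\subsection{Stiffness}

\begin{proof}[Proof of Theorem \ref{B}]
Assume that $\lambda^++\lambda^-\geq0$. If $\lambda^-\geq0$, we apply Corollary \ref{inv}. Otherwise $\nu$ is hyperbolic, and Theorem \ref{A}.(3) gives $I\leq-d(\lambda^++\lambda^-)\leq0$. In both cases $\nu$ is invariant.

If $f^*\Theta=c_f\Theta$, then
$$\log|\det D_xf|=\log|c_f|+\log\Vert\Theta(x)\Vert-\log\Vert\Theta(f(x))\Vert.$$
The left hand side is integrable. The function $\log\Vert\Theta\Vert$ is finite almost everywhere, since $\nu$ is Zariski diffuse. Lemma \ref{cob}, applied with both signs, gives $\lambda^++\lambda^-=\sum\mu(f)\log|c_f|$.
\end{proof}

\subsection{Hyperbolic invariant measures}
We use the following theorem of De Philippis--Rindler \cite{DR}, in the form given in \cite{DMR}. Let $\mathcal C_1,\dots,\mathcal C_n$ be cones in $\R^n$ such that any choice of non-zero vectors $v_i\in\mathcal C_i$ is a basis. Suppose that, for each $i$, a given finite measure is an average of measures which are absolutely continuous with respect to length on Lipschitz curves directed by $\mathcal C_i$. Then this measure is absolutely continuous on $\R^n$.

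\begin{proof}[Proof of Theorem \ref{C} under hypothesis (b)]
Theorem \ref{A}.(3) applies to both $\mu$ and $\check\mu$. It gives $\lambda^+=|\lambda^-|$, and then $h=d\lambda^+=\check d\lambda^+$. So $d=\check d$. The unstable conditional measures are invariant by $V\subset E^u$, and the stable ones by $\check V\subset E^s$.

Let $K$ be a compact set of large measure on which the charts and all our fields of subspaces are continuous. We may assume that $K\subset G_{2^{-i}}\cap\check G_{2^{-i}}$ for all large $i$. Recall that $m=\mu^\Z\otimes\nu$. It therefore suffices to treat the restriction of $\nu$ to a typical slice $K_\omega$, in a small coordinate neighborhood of a point $x_0\in K_\omega$.

We disintegrate this restriction along small pieces of unstable manifolds, and then along parallel real lines with direction in $V$. We do the same on the stable side. This gives $2d$ decompositions into absolutely continuous measures on curves. The curves are directed by narrow cones around the vectors of a basis of $V\oplus\check V$ at $(\omega,x_0)$. If $d=2$, the theorem above shows that $\nu$ is absolutely continuous.

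Assume that $d=1$. By Proposition \ref{plane}.(1), the stable conditional measure charges the line $V^s$. As it is locally finite and invariant by $\check V$, we have $\check V=V^s$. Likewise $\check V^s=V$.

Let $p=(\omega,x)\in K$, and let $x'=\phi_p(u,s)\in K_\omega$ with $s\neq0$. By Lemma \ref{pairs}.(2), Proposition \ref{drift} and Proposition \ref{plane}.(2), the angle between $se^s_p$ and $V^s(p)$ tends to zero uniformly as $x'\to x$. The same argument for $F^{-1}$ applies to $ue^u_p$ and $V(p)$. Hence, uniformly on $K_\omega$,
$$\dist(x'-x,P(x))=o(|x'-x|).$$
Near $x_0$, the set $K_\omega$ is thus a graph over a compact subset of $P(x_0)$. By Whitney's extension theorem, it lies in a $C^1$ graph tangent to $P$ along $K_\omega$. This graph is totally real near $x_0$. We project the two decompositions on $P(x_0)$ and apply the theorem above with $n=2$. It follows that the measure is absolutely continuous with respect to the area of the graph.
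\end{proof}

\subsection{Elements of positive entropy}
It remains to show that (a) implies (b). We begin, as Cantat--Dujardin \cite{CD} do in the real case, with Ledrappier's invariance principle. We then conclude with Proposition \ref{nofamily}.

\begin{proof}[Proof of Theorem \ref{C} under hypothesis (a)]
Let $\mu$ be symmetric, with support a finite generating set of $\Gamma$. Then $\lambda^+=-\lambda^-$. Suppose that $\nu$ is not hyperbolic, so that both exponents vanish.

The lifts of $\nu$ to $\PP(TX)$ form a compact convex set, on which convolution by $\mu$ acts continuously. Some lift $\int\vartheta_x\,d\nu(x)$ is therefore stationary. Ledrappier's theorem \cite{Le}, \cite[Theorem 7.2]{Vi} says that when the extremal exponents of an integrable linear cocycle are equal, every invariant measure of the projective cocycle has an equivariant disintegration. Applied over $\mu^\N\otimes\nu$, it gives $(D_xg)_*\vartheta_x=\vartheta_{g(x)}$ for all $g\in\Gamma$ and almost every $x$.

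Consider the ergodic components of $\nu$ for $f$. Almost all of them are adapted and carried by $X^\circ$, and a positive proportion have positive entropy. The latter are hyperbolic, by Corollary \ref{inv} for the Dirac masses at $f$ and $f^{-1}$. On such a component, Poincar\'e recurrence forces $\vartheta_x$ to be carried by $\{E^s_f(x),E^u_f(x)\}$. Replacing $f$ with $f^{-1}$ if necessary, we find an $f$-invariant set $A$ of positive measure, made of such components, on which $\vartheta_x(\{E^s_f(x)\})\geq1/2$.

Let $\tilde A\subset\PP(TX)$ be the graph of $E^s_f$ over $A$, and put $Y:=\bigcup_{g\in\Gamma}g\tilde A$. Almost every fiber of $Y$ has at most two points. So the counting measure on the fibers defines a finite $\Gamma$-invariant measure on $Y$. To $y=(x,E)\in g\tilde A$, we attach the image by $g$ of the stable curve of $f$ at $g^{-1}(x)$. It has finite order, by Lemmas \ref{order} and \ref{fmt}.(1).

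We claim that the germ of this curve almost surely does not depend on $g$. It suffices to consider $y\in\tilde A\cap g\tilde A$. Let $B\subset A$ be the set of points where the two germs, which are tangent, differ. By Lemma \ref{tang}, $B$ meets each stable manifold of $f$ in a countable set, and so does $\bigcup_{n\in\Z}f^n(B)$. If $\nu(B)>0$, this union has full measure for some component of positive entropy. This contradicts Proposition \ref{entropy}.(2) with $D=0$, and proves the claim.

We now choose $g$ measurably and normalize the parametrizations. This gives a family satisfying (1)--(3) of Proposition \ref{nofamily}, for a typical $\Gamma$-ergodic component $\tilde\nu$ of the measure on $Y$. This component projects to $\nu$. Since it is invariant, the map $g\mapsto\int\log\Vert Dg|_E\Vert\,d\tilde\nu$ is a homomorphism from $\Gamma$ to $\R$. Its average for the symmetric measure $\mu$ is zero, which contradicts Proposition \ref{nofamily}. Hence $\nu$ is hyperbolic, and (b) holds.
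\end{proof}

\end{document}
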